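\documentclass[11pt, a4paper]{article}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Set-up}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}}
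\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Compatible systems with a prescribed completion\\ and the inverse Galois problem for Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an exponent $d$ and a Chevalley type other than $F_4$ and $E_8$. We show that every Chebotarev set of primes contains a positive density of primes $\ell$ for which the simple group of that type over $\FF_{\ell^d}$ is a Galois group. The base field is $\QQ$ if $-1$ lies in the Weyl group, and any given imaginary quadratic field otherwise. Finitely many types and exponents can therefore be realised for the same primes. We deduce that, for every $d$, there is a single set of primes $\ell$ of positive density for which all the groups $\PSp_{2n}(\FF_{\ell^d})$, $n\ge 1$, are Galois groups over $\QQ$. The proof prescribes the image of a compatible system exactly at one auxiliary prime $p$, and transports this information to the primes which have the same Frobenius class as $p$ in a suitable number field.
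\end{abstract}

\section{Introduction}

This article is about realising finite simple groups of Lie type over $\FF_{\ell^d}$ as Galois groups, when the type and the exponent $d$ are given in advance.

Dieulefait and Wiese \cite{DW} realised $\PSL_2(\FF_{\ell^d})$ over $\QQ$ for a positive density of primes $\ell$. Using the huge image theorem of \cite{ADW}, Arias-de-Reyna, Dieulefait, Shin and Wiese \cite{ADSW} proved the same for one of the two groups $\PSp_{2n}(\FF_{\ell^d})$ and $\mathrm{PGSp}_{2n}(\FF_{\ell^d})$, for each pair $(n,d)$. In both cases the primes are selected by a coefficient field of which only a cyclotomic subfield is known. The arguments thus give no control on the position of these sets of primes, and no reason for two of them to meet. Under Maeda's conjecture, Wiese \cite{Wie} obtained density one for $\PSL_2$ ($d$ even) and $\mathrm{PGL}_2$ ($d$ odd).

For other types, the automorphic results of Khare, Larsen and Savin \cite{KLS} and of Zenteno \cite{Zen} leave the exponent undetermined. Geometric methods determine it, but they concern small exponents (for instance \cite{Zyw1,Zyw2} for $d=1$), or ranks which are large in terms of the field \cite{TV,DR,Nes}; see \cite{MM} for a survey.

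We treat every exponent and every rank, for all Chevalley types but two, and we obtain the simple group itself. Moreover, we find the primes $\ell$ inside any prescribed Chebotarev set. The idea is to prescribe a \emph{completion} of the coefficient field instead of a subfield. At an auxiliary prime $p$ we lift a representation with solvable image to one whose projective image is open in the split group over the unramified extension of $\QQ_p$ of degree $d$. Nothing new is realised at $p$. But almost every prime $\ell$ which behaves like $p$ in a suitable number field inherits the same algebraic group and the same degree, and at such $\ell$ the residual image is huge.

\subsection*{Statement of the results}

We write $\Gamma_F$ for the absolute Galois group of a field $F$. Densities are Dirichlet densities, and \emph{almost all} means all outside a set of density zero.

\begin{setup}\label{setup}
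Let $G$ be a split, simply connected, almost simple group over $\ZZ$, not of type $F_4$ or $E_8$, with centre $Z$, split maximal torus $T$ and Weyl group $W$. Put $S_G(q)=G(\FF_q)/Z(\FF_q)$. If $-1\in W$ (types $A_1$, $B_n$, $C_n$, $D_{2m}$, $G_2$, $E_7$), let $K=\QQ$. Otherwise (types $A_n$ with $n\geq 2$, $D_{2m+1}$, $E_6$), let $K$ be any imaginary quadratic field.
\end{setup}

\begin{defi}
Let $M/\QQ$ be a finite Galois extension containing $K$, and let $C$ be a conjugacy class of $\Gal(M/\QQ)$ contained in $\Gal(M/K)$. The set $\cP(M,C)$ of primes which are unramified in $M$ with Frobenius class $C$ is called a \emph{Chebotarev set}. A set $X$ of primes is \emph{Chebotarev dense} if every Chebotarev set contains a Chebotarev set almost all of whose primes lie in $X$.
\end{defi}

A Chebotarev dense set contains a subset of positive density. For $K=\QQ$ it contains one in every coprime residue class. Finite intersections of Chebotarev dense sets are Chebotarev dense. Our main result is the following.

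\begin{thm}\label{thm:main}
Assume Set-up~\ref{setup} and let $d\geq 1$. The set of primes $\ell$ such that $S_G(\ell^d)$ is a Galois group over $K$ is Chebotarev dense.
\end{thm}

\begin{cor}\label{cor:simult}
Let $N\geq 1$. Every coprime residue class contains a set of primes $\ell$ of positive density such that the groups
$$\PSL_2(\FF_{q}),\quad \PSp_{2n}(\FF_{q}),\quad \Omega_{2n+1}(\FF_{q}),\quad \mathrm{P}\Omega^+_{4n}(\FF_{q}),\quad G_2(\FF_{q}),\quad S_{E_7}(q),$$
for all $2\le n\le N$ and all $q=\ell^d$ with $d\le N$, are Galois groups over $\QQ$.
\end{cor}

Since the Chebotarev set is arbitrary, Theorem~\ref{thm:main} can also be combined with geometric constructions in large rank, which impose congruences on $\ell$. In this way we obtain the whole symplectic series over one finite field.

\begin{thm}\label{thm:sp}
Let $N\geq 1$. The set of primes $\ell$ such that $\PSp_{2n}(\FF_{\ell^d})$ is a Galois group over $\QQ$ for all $n\geq 1$ and all $d\le N$ is Chebotarev dense.
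\end{thm}

Theorem~\ref{thm:main} follows from two results on compatible systems. By a \emph{compatible system} we mean a weakly compatible system in the sense of \cite[\S5.1]{BLGGT}. We attach to $G$ the following representations $V_i$: the standard one for $A_n$ and $C_n$, the spin representation for $B_n$, the two half-spin representations for $D_n$, and an irreducible representation of dimension $7$, $27$, $56$ for $G_2$, $E_6$, $E_7$, respectively. Their sum is faithful, so that $G\subset \GL_V:=\prod_i\GL(V_i)$. Let $Z_V$ be the centre of $\GL_V$.

\begin{defi}\label{defi:shape}
Let $p$ be a prime and $k/\QQ_p$ the unramified extension of degree $d$. A continuous representation $r=(r_i):\Gamma_K\to\GL_V(\Qbar_p)$ has \emph{shape $(G,d)$} if
\begin{enumerate}[(1)]
\item $r(\Gamma_K)\subset \mu\cdot G(k)$ for a finite subgroup $\mu\subset Z_V(\Qbar_p)$;
\item $r(\Gamma_K)\cap G(k)$ is open in $G(k)$;
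\item each $r_i$ belongs to a compatible system.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:transfer}
Assume Set-up~\ref{setup}, and suppose that there is a $p$-adic representation of shape $(G,d)$. Then every Chebotarev set containing $p$ contains a Chebotarev set, for almost all of whose primes $\ell$ the group $S_G(\ell^d)$ is a Galois group over $K$.
\end{thm}

\begin{thm}\label{thm:exist}
Assume Set-up~\ref{setup} and let $d\geq 1$. Every Chebotarev set contains a prime $p$ for which there is a $p$-adic representation of shape $(G,d)$.
\end{thm}

We do not prove that the sets in Theorems~\ref{thm:main} and~\ref{thm:sp} have density one, and we do not treat twisted groups. The types $F_4$ and $E_8$ are excluded because they have no nontrivial representation whose weights all have multiplicity one.

Several ingredients come from earlier work. Geometric lifts with a prescribed coefficient ring go back to Ramakrishna \cite{Ram}, and we use the general theorem of Fakhruddin, Khare and Patrikis \cite{FKP}. Residual representations in the normaliser of a torus were used by Tang \cite{Tan} and in \cite{E6}. Placing $G$-valued representations in compatible systems through a minuscule representation is the method of \cite{E6,PT}. Reading off monodromy groups from the tori through Frobenius elements is an idea of Serre and of Larsen and Pink \cite{LP}.

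Section~\ref{sec:groups} contains the group theory. Theorems~\ref{thm:transfer} and~\ref{thm:exist} are proved in Sections~\ref{sec:transfer} and~\ref{sec:exist}, and the applications in Section~\ref{sec:appl}.

\section{Representations with weights of multiplicity one}\label{sec:groups}

Throughout the section we assume Set-up~\ref{setup} and work in characteristic zero. Let $\Omega_i$ be the set of weights of $V_i$. All weights have multiplicity one. Unless $G$ is of type $G_2$, each $V_i$ is minuscule, so $\Omega_i$ is a single $W$-orbit.

\subsection{Recognising the group from its torus}

Let $D_V\subset\GL_V$ be the diagonal torus for a basis of weight vectors. The group $\Sigma=\prod_i\mathrm{Sym}(\Omega_i)$ acts on $D_V$ and contains $W$. Let $\ch:\GL_V\to D_V/\Sigma$ send an element to its tuple of characteristic polynomials. Then $\ch(G)=\ch(T)$ is closed and defined over $\QQ$, and its preimage in $D_V$ is $\bigcup_{\pi\in\Sigma}\pi(T)$.

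\begin{lem}\label{lem:recog}
Let $L$ be a field of characteristic zero.
\begin{enumerate}[(a)]
\item The stabiliser of $T$ in $\Sigma$ is $W$.
\item A connected reductive $L$-subgroup $H\subset\GL_V$ with maximal torus $T$ and Weyl group $W$ is conjugate to $G$ under $\GL_V(L)$.
\item The normaliser of $G$ in $\GL_V(\overline L)$ is $Z_V(\overline L)\cdot G(\overline L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) An element of the stabiliser is given by an automorphism of $X^*(T)$ preserving each $\Omega_i$. It preserves the $W$-invariant form $\sum_{\lambda\in\Omega_1}\lambda^2$, so it is an isometry. For $B_n$, $C_n$ and $G_2$, the nonzero weights are the vertices of a cube, a cross-polytope and a regular hexagon, whose symmetry groups are $W$. In the simply laced types, the roots are the shortest nonzero differences of elements of $\Omega_1$. The isometry is then the product of an element of $W$ and a diagram automorphism. Every nontrivial diagram automorphism moves the highest weight of some $V_i$, so it does not occur.

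(b) For $G_2$, the group $H$ is split of type $G_2$ and $V_1$ is its $7$-dimensional representation. Consider the other types. The groups $H$ and $G$ have the same reflections, so their roots are pairwise proportional. Let $\alpha$ be a root of $G$ and $\alpha'$ the root of $H$ in the same direction. Choose $\lambda\in\Omega_1$ with $s_\alpha\lambda=\lambda-\alpha$. The $\alpha'$-string from $\lambda$ to $s_\alpha\lambda$ lies in $\Omega_1$. All elements of $\Omega_1$ have the same length, so the string has no interior point, and $\alpha'=\alpha$. Thus $H$ and $G$ are split groups with the same root datum, and each $V_i$ has the same character for both.

(c) An automorphism of $G$ which fixes the isomorphism class of each $V_i$ is inner. Now apply Schur's lemma.
\end{proof}

Call $t\in T$ \emph{generic} if it has distinct eigenvalues on each $V_i$ and $\pi(t)\notin T$ for all $\pi\in\Sigma\setminus W$. By Lemma~\ref{lem:recog}(a), the generic elements form a dense open $W$-stable subset of $T$, defined over $\QQ$. A generic element $t$ has trivial stabiliser in $W$, and
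\begin{equation}\label{eq:generic}
t'\in T,\quad \ch(t')=\ch(t)\quad\Longrightarrow\quad t'\in Wt.
\end{equation}

\subsection{The Chevalley involution and the Tits group}

Let $\omega$ be the Chevalley involution, given by $\omega(x_\alpha(u))=x_{-\alpha}(-u)$. We recall its standard properties. It inverts $T$, so that $t\omega$ is geometrically conjugate to $\omega$ for every $t\in T$. Its fixed space in the Lie algebra has the dimension of the flag variety. It fixes the elements $x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$, which generate the Tits group $N_G(T)(\ZZ)$. Finally, each $V_i$ carries a nondegenerate symmetric bilinear form, the contravariant form, with
\begin{equation}\label{eq:form}
\langle gx,\omega(g)y\rangle=\langle x,y\rangle\qquad(g\in G).
\end{equation}
Let $\cG$ be the group of automorphisms of $G$ generated by $G^{\ad}$ and $\omega$. It equals $G^{\ad}$ if $-1\in W$, and $G^{\ad}\rtimes\ZZ/2$ otherwise.

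\begin{lem}\label{lem:omega}
If $-1\in W$, then $\omega$ is conjugation by an element of $G(\QQ)$.
\end{lem}

\begin{proof}
In this case $X^*(T)\otimes\QQ$ has a basis of strongly orthogonal roots. The subgroups $\mathrm{SO}_2$ of the corresponding commuting copies of $\SL_2$ generate a maximal $\QQ$-torus $T'$, which $\omega$ fixes pointwise. It splits over $\QQ(\sqrt{-1})$, and complex conjugation acts on its cocharacters by $-1$. Being inner, $\omega$ equals $\xi(-1)$ for a cocharacter $\xi$ of $T'/Z$. As $Z$ is killed by $2$, we may regard $2\xi$ as a cocharacter of $T'$. The element $(2\xi)(\sqrt{-1})$ is fixed by complex conjugation and induces $\omega$.
\end{proof}

\begin{lem}\label{lem:tits}
If $G$ is not of type $G_2$, there is a finite solvable subgroup $B\subset N_G(T)(\ZZ)$ which is transitive on each $\Omega_i$.
\end{lem}

\begin{proof}
The Tits group is an extension of $W$ by a $2$-group, so it suffices to find such a subgroup in $W$. For $A_n$ take the group generated by an $(n+1)$-cycle. For $B_n$ and $D_n$ take the sign changes in $W$, and for $C_n$ take $(\ZZ/2)^n\rtimes\ZZ/n$. For $E_6$ take a Sylow $3$-subgroup, which is transitive because $27$ is a power of $3$. For $E_7$, the restriction of $V_1$ to the subsystem $A_7$ is the sum of the exterior square of the standard representation and its dual. The group $\FF_8\rtimes\FF_8^\times\subset W(A_7)$ is doubly transitive on eight letters, so $\{\pm1\}\times(\FF_8\rtimes\FF_8^\times)$ is transitive on the $56$ weights.
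\end{proof}

\section{Compatible systems with huge image}\label{sec:transfer}

The aim of this section is Theorem~\ref{thm:transfer}.

\subsection{The results of Serre and Larsen}

We use three known facts. First, in a compatible system the component group of the Zariski closure of the image is independent of the member (Serre; see \cite[Lemma 5.3.1]{BLGGT}). Secondly, let $L$ be a field of characteristic zero. A semisimple representation over $\overline L$ with traces in $L$ can be defined over $L$ if some element of the image has distinct eigenvalues, all in $L$ \cite[Lemma A.1.5]{BLGGT}. The third fact is \cite[Theorem 3.17]{Lar}.

\begin{thm}[Larsen]\label{thm:larsen}
Let $F$ be a number field and let $R_\ell:\Gamma_F\to\GL_m(\QQ_\ell)$, for all large $\ell$, be semisimple representations, unramified outside $\ell$ and a fixed finite set, whose Frobenius characteristic polynomials are rational and independent of $\ell$. Let $H_\ell$ be the identity component of the Zariski closure of the image, and $H_\ell^{\mathrm{sc}}$ the simply connected cover of $H_\ell^{\ad}$. For almost all $\ell$, the preimage in $H_\ell^{\mathrm{sc}}(\QQ_\ell)$ of the image of $R_\ell(\Gamma_F)\cap H_\ell(\QQ_\ell)$ in $H_\ell^{\ad}(\QQ_\ell)$ is a hyperspecial maximal compact subgroup.
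\end{thm}

\subsection{Passing from one prime to another}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $r$ have shape $(G,d)$, and let $p\in\cP(M,C)$. We take $\Qbar\subset\Qbar_p$ and fix a Frobenius lift $\sigma\in\Gamma_{\QQ_p}$. Then $\sigma|_M\in C$, and $\sigma^d$ is a Frobenius lift for $k$. For an embedding $\iota:\Qbar\to\Qbar_\ell$, let $r_\iota:\Gamma_K\to\GL_V(\Qbar_\ell)$ be given by the corresponding members of the compatible systems. Define the finite abelian extension $K_1/K$ by $\Gamma_{K_1}=r^{-1}(G(k))$.

\medskip\noindent\emph{Step 1: the Chebotarev set.}
For each $w\in W$, choose an unramified maximal torus $T_w\subset G_k$ whose $k$-points are conjugate to elements $t\in T(\Qbar_p)$ with $\sigma^d(t)=w(t)$. The $G(k)$-conjugates of those points for which $t$ is generic form an open subset of $G(k)$. It meets $r(\Gamma_{K_1})$, since open subgroups of $T_w(k)$ are Zariski dense in $T_w$. By Chebotarev's theorem there is a prime $v_w\nmid p$ of $K_1$, unramified for the systems, such that $r(\Frob_{v_w})$ is conjugate to a generic $t_w\in T(\Qbar)$ with
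\begin{equation}\label{eq:tw}
\sigma^d(t_w)=w(t_w).
\end{equation}
Next, $r(\Gamma_{K_1})$ is Zariski dense in $\Res_{k/\QQ_p}G$. So there is a further such prime $v_0$, for which $r(\Frob_{v_0})$ is conjugate to a generic $t_0\in T(\Qbar)$ with
\begin{equation}\label{eq:t0}
\sigma^j(\tr\Ad t_0)\neq\tr\Ad t_0\qquad(0<j<d).
\end{equation}
Let $E/\QQ$ be a finite Galois extension containing $M$, the coefficient fields of the systems, and the coordinates of $t_0$, of all $t_w$ and of all elements of $\mu$. Let $C'$ be the class of $\sigma|_E$. Then $\cP(E,C')\subset\cP(M,C)$.

Let $\ell\in\cP(E,C')$ lie below none of the chosen primes. Let $\varphi\in\Gamma_{\QQ_\ell}$ be a Frobenius lift, and choose $\iota$ with $\varphi\iota=\iota\sigma$ on $E$. Let $L/\QQ_\ell$ be unramified of degree $d$. Then $\iota$ maps the elements of $E$ fixed by $\sigma^d$ into $L$. Put $\Delta=r_\iota(\Gamma_{K_1})$, $\gamma_w=r_\iota(\Frob_{v_w})$ and $\gamma_0=r_\iota(\Frob_{v_0})$.

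\medskip\noindent\emph{Step 2: after conjugation, $\Delta$ is a Zariski dense subgroup of $G(L)$.}
The Frobenius characteristic polynomials over $K_1$ have coefficients in $E\cap k$, so the traces of $\Delta$ on each $V_i$ lie in $L$. By \eqref{eq:tw} for $w=1$, the element $\gamma_1$ has distinct eigenvalues in $L$ on each $V_i$. We may therefore assume that $\Delta\subset\GL_V(L)$ and that $\gamma_1$ is diagonal.

The Zariski closure $H$ of $\Delta$ is reductive. It is connected because the closure $G$ of $r(\Gamma_{K_1})$ is connected. A maximal torus $T_H$ of $H$ containing $\gamma_1$ lies in $D_V$. By compatibility and Chebotarev's theorem, $\ch(T_H)=\ch(H)=\ch(G)=\ch(T)$. Hence $T_H=\pi(T)$ for some $\pi\in\Sigma$, and we may assume $T_H=T$. By Lemma~\ref{lem:recog}(a), the Weyl group $W_H$ of $H$ is contained in $W$.

Let $w\in W$. The element $\gamma_w$ is conjugate in $H(\Qbar_\ell)$ to some $t'\in T(\Qbar_\ell)$. By \eqref{eq:generic} we have $t'=u(\iota t_w)$ with $u\in W$, so \eqref{eq:tw} gives $\varphi^d(t')=uwu^{-1}(t')$. On the other hand, $\gamma_w\in H(L)$, so $\varphi^d(t')$ is $H$-conjugate to $t'$ and thus lies in $W_Ht'$. As $t'$ has trivial stabiliser, $uwu^{-1}\in W_H$. So $W_H$ meets every conjugacy class of $W$, and $W_H=W$ by Jordan's lemma. By Lemma~\ref{lem:recog}(b) we may assume $H=G$.

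\medskip\noindent\emph{Step 3: $\Delta$ is Zariski dense in $\Res_{L/\QQ_\ell}G$.}
We must show that the tuples $(\varphi^j\gamma)_{0\le j<d}$, for $\gamma\in\Delta$, are dense in $G^d$. Their closure surjects onto each factor. If it were a proper subgroup, then by Goursat's lemma two of its projections to $G^{\ad}$ would differ by an automorphism. Some $\varphi^j$ with $0<j<d$ would then fix $\tr\Ad\gamma$ for all $\gamma\in\Delta$. But $\gamma_0$ is $G$-conjugate to $\iota t_0$ by \eqref{eq:generic}, and this contradicts \eqref{eq:t0}.

\medskip\noindent\emph{Step 4: $r_\iota(\Gamma_K)\subset\iota(\mu)\cdot G(L)$.}
Let $g\in\Gamma_K$, choose $z\in\mu$ with $r(g)\in zG(k)$, and put $x=\iota(z)^{-1}r_\iota(g)$. For every Frobenius element $g'\in g\Gamma_{K_1}$, the point $\ch(z^{-1}r(g'))$ lies in $\ch(T)$ and has coordinates in $E\cap k$. By compatibility and continuity, $\ch(x\Delta)$ consists of $L$-points of $\ch(T)$.

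In particular $\tr(x\gamma\,|\,V_i)\in L$ for all $\gamma\in\Delta$. As $\Delta$ spans $\mathrm{End}(V_i\otimes L)$, we get $x\in\GL_V(L)$. Moreover $x$ normalises $\Delta$, and hence $G$. By Lemma~\ref{lem:recog}(c) we have $xG=z'G$ for some $z'\in Z_V(\Qbar_\ell)$. Zariski density gives $\ch(z'T)\subset\ch(T)$, so $z'T=\pi(T)$ for some $\pi\in\Sigma$. This coset contains $1$, so $z'\in T$. Therefore $x\in G(\Qbar_\ell)\cap\GL_V(L)=G(L)$.

\medskip\noindent\emph{Step 5: conclusion.}
The field $E$ contains the eigenvalues of $t_1$. So for every place $\lambda$ of $E$ of large residue characteristic, the restriction to $\Gamma_{K_1}$ of the $\lambda$-adic member of each system is defined over $E_\lambda$. Restricting scalars and summing over $i$ and $\lambda\mid\ell$, we obtain a system $R_\ell$ as in Theorem~\ref{thm:larsen}. By Step~3, $\Res_{L/\QQ_\ell}G$ is a quotient of $H_\ell$, hence a direct factor of $H_\ell^{\mathrm{sc}}$. Thus, for almost all $\ell\in\cP(E,C')$, there is a hyperspecial subgroup $U\subset G(L)$ whose image in $G^{\ad}(L)$ is contained in that of $\Delta$.

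By Step~4, dividing $r_\iota$ by scalars gives a homomorphism $\Gamma_K\to G(L)/Z(L)$. The preimage in $G(L)$ of its image is compact and contains $U$, so it equals $U$. Hence $U/Z(L)$ is a quotient of $\Gamma_K$. Since $G$ is split, the reduction of $U$ is $G(\FF_{\ell^d})$, and $U/Z(L)$ surjects onto $S_G(\ell^d)$.
\end{proof}

\section{Compatible systems with a prescribed completion}\label{sec:exist}

We now turn to Theorem~\ref{thm:exist}. Let $\cO$ be the ring of integers of $k$, let $c\in\Gamma_\QQ$ be a complex conjugation, and let $\chi$ be the $p$-adic cyclotomic character.

\subsection{Lifting results}

The following is a special case of \cite[Theorem A]{FKP}. In general that theorem enlarges $\cO$, but only in order to find formally smooth local points. Under our hypothesis (c) the lift is $\cO$-valued; see the remarks following Theorem~A, and \S1.3, of \cite{FKP}.

\begin{thm}[Fakhruddin, Khare, Patrikis]\label{thm:fkp}
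Let $p$ be large in terms of $G$. Let $\overline\rho:\Gamma_\QQ\to\cG(\cO/p)$ be unramified outside a finite set $S\ni p$, with $\overline\rho^{-1}(G^{\ad})=\Gamma_K$. Assume that
\begin{enumerate}[(a)]
\item the fixed space of $\overline\rho(c)$ in the Lie algebra has the dimension of the flag variety;
\item $\overline\rho(\Gamma_{K(\zeta_p)})$ lies in no proper parabolic subgroup of $G^{\ad}$ over $\Fbar_p$;
\item for each $v\in S$ we are given a lift $\rho_v:\Gamma_{\QQ_v}\to\cG(\cO)$ which is a formally smooth point of the generic fibre of the local lifting ring. Here $\rho_p$ is de Rham with regular Hodge--Tate cocharacter, and the ring at $p$ is the potentially semistable one with the inertial and Hodge types of $\rho_p$.
\end{enumerate}
Then $\overline\rho$ has a finitely ramified lift $\rho:\Gamma_\QQ\to\cG(\cO)$ with open image, such that $\rho|_{\Gamma_{\QQ_p}}$ lies on the irreducible component through $\rho_p$.
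\end{thm}

We also need two facts from \cite[\S3.3]{BG}. For a semisimple group and a regular Hodge type over $\QQ_p$, the generic fibres of the potentially semistable and potentially crystalline lifting rings are equidimensional. Their dimension is that of the group plus that of its flag variety. A point is formally smooth if the Tate twist $\Ad(1)$ of its adjoint Weil--Deligne representation has no invariants.

The next result is \cite[Theorem 5.5.1]{BLGGT} for our field $K$.

\begin{thm}[Barnet-Lamb, Gee, Geraghty, Taylor]\label{thm:blggt}
Let $p\geq 2(m+1)$ and let $s:\Gamma_K\to\GL_m(\Qbar_p)$ be continuous and finitely ramified. Assume that
\begin{enumerate}[(a)]
\item there are a nondegenerate symmetric pairing and a character $\nu$ of $\Gamma_\QQ$, with $\nu(c)=-1$ if $K\neq\QQ$, such that $\langle s(g)x,s(cgc)y\rangle=\nu(g)\langle x,y\rangle$ for all $g\in\Gamma_K$;
\item at each prime above $p$, $s$ is potentially diagonalisable with distinct Hodge--Tate weights;
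\item the reduction of $s$ is irreducible on $\Gamma_{K(\zeta_p)}$.
\end{enumerate}
Then $s$ belongs to a compatible system.
\end{thm}

Recall that a potentially crystalline representation is potentially diagonalisable if it lies on the same geometric irreducible component of a potentially crystalline lifting ring as a sum of characters.

\subsection{Representations with solvable image}

\begin{lem}\label{lem:real}
Let $B$ be a finite solvable group and $M'/\QQ$ a finite Galois extension. There is a totally real Galois extension of $\QQ$ with group $B$ which is linearly disjoint from $M'$.
\end{lem}

\begin{proof}
Write $B=\Phi/R$ with $\Phi$ free of finite rank. Let $\widehat B=\Phi/R^2$, where $R^2$ is generated by the squares of elements of $R$. This is a finite solvable group. If $x\in\Phi\setminus R$ and $x^2\in R$, then $\langle R,x\rangle$ is free, so its map onto $\langle R,x\rangle/R=\ZZ/2$ lifts to $\ZZ/4$. The lift kills $R^2$ but not $x^2$. Hence every involution of $\widehat B$ is trivial in $B$.

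By Shafarevich's theorem \cite[(9.6.1)]{NSW}, $\widehat B^N$ is a Galois group over $\QQ$ for all $N$. This gives $N$ linearly disjoint totally real fields with group $B$. Their intersections with $M'$ are linearly disjoint too, so one of these is $\QQ$ once $2^N>[M':\QQ]$.
\end{proof}

\begin{prop}\label{prop:seed}
Every Chebotarev set $\cP(M,C)$ contains arbitrarily large primes $p$ for which there is $\rho_0:\Gamma_\QQ\to\cG(\ZZ_p)$ with finite image, such that
\begin{enumerate}[(i)]
\item $\rho_0^{-1}(G^{\ad})=\Gamma_K$, and $\rho_0(\Gamma_K)$ lies in the image of $G(\ZZ_p)$;
\item $\rho_0(c)$ is conjugate to $\omega$ under $G^{\ad}(\Qbar_p)$;
\item $\rho_0|_{\Gamma_{\QQ_p}}$ lifts to a homomorphism $\tau:\Gamma_{\QQ_p}\to T(\ZZ_p)$;
\item the preimage of $\rho_0(\Gamma_{K(\zeta_p)})$ in $G(\ZZ_p)$ is absolutely irreducible on each $V_i$ modulo $p$.
\end{enumerate}
\end{prop}

\begin{proof}
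Suppose first that $G$ is not of type $G_2$. If $K\neq\QQ$, put $K_0=K$. Otherwise let $K_0$ be an imaginary quadratic field not contained in $M$. Take $B$ from Lemma~\ref{lem:tits}, and a totally real field $F$ with group $B$ which is linearly disjoint from $MK_0$. Infinitely many $p\in\cP(M,C)$ split completely in $FK_0$; fix a large one.

Since $\omega$ fixes $B$, the group $\Gal(FK_0/\QQ)=B\times\langle\omega\rangle$ acts on the group $A\cong T(\FF_p)$ of points of order dividing $p-1$ in $T(\ZZ_p)$. Put $\Pi=\Gal(FK_0(\zeta_p)/\QQ)=B\times\langle\omega\rangle\times\FF_p^\times$. By Ikeda's theorem, a finite split embedding problem with abelian kernel over a Hilbertian field has a surjective solution \cite[\S16.4]{FJ}. So $\Gamma_\QQ\to\Pi$ lifts to a surjection onto $A\rtimes\Pi$. Let $\rho_0$ be the composite
$$\Gamma_\QQ\twoheadrightarrow A\rtimes\Pi\twoheadrightarrow A\rtimes(B\times\langle\omega\rangle)\longrightarrow\cG(\ZZ_p).$$
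Property (i) holds by construction and Lemma~\ref{lem:omega}, as $p$ is large. Since $F$ is totally real, $c$ maps into $A\omega$, which gives (ii). Since $p$ splits in $FK_0$, the group $\Gamma_{\QQ_p}$ maps into $A$, which gives (iii). The preimage in (iv) contains $A$ and $B$. For large $p$ the elements of $\Omega_i$ are distinct characters of $T(\FF_p)$, and $B$ permutes them transitively. This gives (iv).

Now let $G$ be of type $G_2$. The Cayley octonions have imaginary units $e_j$, $j\in\ZZ/7$, with $e_je_{j+1}=e_{j+3}$. The automorphisms which change signs of the $e_j$ form a group $A\cong(\ZZ/2)^3$. Together with the shift $j\mapsto j+1$ they generate $\Lambda=A\rtimes\ZZ/7$, and $A$ is an irreducible $\FF_2[\ZZ/7]$-module. For $p>7$ the octonions split over $\ZZ_p$, so $\Lambda\subset G(\ZZ_p)$. The $e_j$ afford the seven nontrivial characters of $A$, so $\Lambda$ is absolutely irreducible on $V_1$ modulo $p$.

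Take a cyclic field $F$ of degree $7$ not contained in $M$, and a prime $u$ which splits in $F$ and is unramified in $M$. Choose $a\in F^\times$ which is negative at exactly one real place and has odd valuation at exactly one prime above $u$. The Galois closure of $F(\sqrt a)$ yields
$$\rho_0:\Gamma_\QQ\to\FF_2[\ZZ/7]\rtimes\ZZ/7\twoheadrightarrow\Lambda,$$
under which $c$ and the inertia group at $u$ have nontrivial image in $A$. It follows that $\rho_0(\Gamma_M)=\Lambda$. So infinitely many $p\in\cP(M,C)$ split completely in the field cut out by $\rho_0$. For these, (i), (iii) and (iv) are clear, and (ii) holds because $G_2$ has a single class of involutions.
\end{proof}

\subsection{Construction of the compatible systems}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Take a large $p$ and $\rho_0,\tau$ as in Proposition~\ref{prop:seed}. Let $\overline\rho$ be the reduction of $\rho_0$, viewed in $\cG(\cO/p)$, and let $S$ consist of $p$ and the primes at which $\rho_0$ ramifies.

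\medskip\noindent\emph{The projective lift.}
Hypotheses (a) and (b) of Theorem~\ref{thm:fkp} follow from (ii) and (iv). For $v\neq p$ put $\rho_v=\rho_0|_{\Gamma_{\QQ_v}}$. Its image is finite, so $H^2(\QQ_v,\Ad\rho_v\otimes k)=0$ by local duality, and it is a formally smooth point.

Choose a regular cocharacter $\eta\in(p-1)X_*(T)$ which separates the elements of each $\Omega_i$. Put $\tau_\eta=\tau\cdot(\eta\circ\chi)$, and let $\rho_p$ be its image in $G^{\ad}(\cO)$. It lifts $\overline\rho|_{\Gamma_{\QQ_p}}$ and is potentially crystalline. The Frobenius eigenvalues on its adjoint Weil--Deligne representation are roots of unity times integral powers of $p^{p-1}$. None of them equals $p^{\pm1}$, so $\rho_p$ is a formally smooth point. Theorem~\ref{thm:fkp} now provides $\rho:\Gamma_\QQ\to\cG(\cO)$ with open image.

\medskip\noindent\emph{The linear lift.}
As $p$ does not divide the order of $Z$, the kernels of reduction of $G(\cO)$ and $G^{\ad}(\cO)$ are canonically isomorphic. Write $\rho(g)=u(g)\rho_0(g)$ with $u(g)$ in this kernel. By (i) and Tate's theorem $H^2(\Gamma_K,\QQ/\ZZ)=0$ (see \cite[\S6]{Ser}), the restriction $\rho_0|_{\Gamma_K}$ lifts to $r_0:\Gamma_K\to\mu\cdot G(\ZZ_p)$ for some finite $\mu\subset Z_V(\Qbar_p)$. Conjugation by $r_0(g)$ and by $\rho_0(g)$ agree, so
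$$r(g):=u(g)r_0(g)$$
is a homomorphism lifting $\rho|_{\Gamma_K}$. It satisfies (1) of Definition~\ref{defi:shape}. It satisfies (2) because $r=u$ on the open subgroup $\ker r_0$. For (3) we check the hypotheses of Theorem~\ref{thm:blggt} for each $r_i$. Hypothesis (c) is (iv).

\medskip\noindent\emph{The pairing.}
The involutions $\rho(c)$ and $\rho_0(c)$ are congruent modulo the odd prime $p$, hence conjugate. By (ii) and \eqref{eq:form}, $V_i\otimes\Qbar_p$ has a nondegenerate symmetric form which is invariant under $(\gamma,\rho(c)(\gamma))$ for all $\gamma\in G$. If $r(g)$ is a scalar multiple of $\gamma$, then $r(cgc)$ is a scalar multiple of $\rho(c)(\gamma)$. Thus $\langle r_i(g)x,r_i(cgc)y\rangle=\nu(g)\langle x,y\rangle$ for a character $\nu$ of $\Gamma_K$. The symmetry of the form gives $\nu(cgc)=\nu(g)$. So if $K\ne\QQ$, we can extend $\nu$ to $\Gamma_\QQ=\Gamma_K\rtimes\langle c\rangle$ by $\nu(c)=-1$. This proves (a).

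\medskip\noindent\emph{The condition at $p$.}
The map $\tau'=u\cdot\tau:\Gamma_{\QQ_p}\to G(\cO)$ lifts $\rho|_{\Gamma_{\QQ_p}}$, and it differs from $r|_{\Gamma_{\QQ_p}}$ by a finite order character with values in $Z_V$. The isogeny $G\to G^{\ad}$ identifies the lifting ring of $\overline\tau$ with that of $\overline\rho|_{\Gamma_{\QQ_p}}$. In its generic fibre, let $X$ be the potentially crystalline locus for $G$ with the types of $\tau_\eta$. Let $Y$ be the potentially semistable locus for $G^{\ad}$ with the types of $\rho_p$. Then $X$ is closed in $Y$, and both are equidimensional of the same dimension. So $X$ is a union of components of $Y$.

The smooth rational point $\rho_p$ lies on a unique component of $Y$, which is therefore geometrically irreducible and contained in $X$. This component contains both $\tau_\eta$ and $\tau'$. Composing with $V_i$ and twisting, we see that $r_i|_{\Gamma_{\QQ_p}}$ is potentially crystalline and lies on the same component as a sum of characters. Up to sign, its Hodge--Tate weights are the distinct integers $\langle\lambda,\eta\rangle$, $\lambda\in\Omega_i$. If $K\neq\QQ$, then by (a) the restriction at the other prime above $p$ is a finite order twist of the dual. This proves (b).
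\end{proof}

\section{Applications to the inverse Galois problem}\label{sec:appl}

\subsection{Symplectic groups of large rank}

For Theorem~\ref{thm:sp} we need realisations in all large ranks, with a bound on the rank which is independent of $\ell$. We obtain them by middle convolution, following the method of Dettweiler and Reiter \cite{DR}. The monodromy group will be identified by the following consequence of \cite[Theorem 7.1]{GS}.

\begin{thm}[Guralnick, Saxl]\label{thm:gs}
Let $V$ be an $\Fbar_\ell$-vector space whose dimension exceeds a suitable absolute constant. Let $\Delta\subset\GL(V)$ be a finite irreducible group which preserves no nontrivial decomposition of $V$ as a direct sum or tensor product, even up to permutation of the terms. Suppose that $0<\rk(g-1)\le4$ for some $g\in\Delta$. Then $\Delta$ has a normal subgroup which is either a finite classical group $\SL$, $\mathrm{SU}$, $\Sp$ or $\Omega$ with natural module $V$, or an alternating group with deleted permutation module $V$.
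\end{thm}

\begin{prop}\label{prop:large}
For every odd prime $m$ there is $n_0(m)$ with the following property. Let $\ell\geq7$ be a prime different from $m$, and let $\FF_q=\FF_\ell(\zeta_m+\zeta_m^{-1})$. Then $\Sp_{2n}(\FF_q)$ is a Galois group over $\QQ$ for all $n\geq n_0(m)$.
\end{prop}

\begin{proof}
Let $Q=\ZZ/m\rtimes\ZZ/4$ be the binary dihedral group. With $\delta=x^2+1$, the field $\QQ(x)(\sqrt{\delta+\sqrt\delta})$ is cyclic quartic over $\QQ(x)$. By Ikeda's theorem it lies in a $Q$-extension. The geometric Galois group is normal in $Q$ and surjects onto $\ZZ/2$, so it is $Q$. The conic $y^2=\delta$ has no nontrivial unramified geometric covers, so some inertia group has order divisible by $m$. After a change of coordinate over $\QQ$, the cover is unramified at $0,1,\infty$. Let $b$ be its number of geometric branch points. All of this depends only on $m$.

The group $Q$ embeds absolutely irreducibly in $\SL_2(\FF_q)$, which gives a sheaf $\mathcal Q$ of rank two. Let $\mathcal E$ be the first cohomology of the Legendre family, with coefficients in $\FF_q$. Its geometric monodromy group is $\SL_2(\FF_\ell)$. The local monodromy is a transvection at $0$ and $1$, and the negative of a transvection at $\infty$. Let $f=f_1f_0$, where $f_1\in\{1,x,x(x-1)\}$ has degree $j$, and $f_0\in\QQ[x]$ is squarefree of degree $e$ and nonzero at $0$, $1$ and the branch points. Writing $\mathcal L(h)$ for the rank one sheaf of $\sqrt h$, put
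$$\mathcal D=\mathcal Q\otimes\mathcal E\otimes\mathcal L(f).$$
Since $Q$ is solvable and $\SL_2(\FF_\ell)$ is perfect, $\mathcal D$ is geometrically absolutely irreducible. It has a perfect symmetric pairing into $\FF_q(-1)$.

Let $\mathcal M$ be the middle convolution of $\mathcal D$ with the quadratic character. It is the lisse sheaf, on the complement in $\mathbb A^1_\QQ$ of the singular points of $\mathcal D$, whose stalk at $t$ is the parabolic $H^1$ of $\mathcal D\otimes\mathcal L(t-x)$. Poincar\'e duality gives it a perfect alternating pairing into $\FF_q(-2)$. Hence the arithmetic monodromy group of $\mathcal M(1)$ lies in $\Sp_{2n}(\FF_q)$, where $2n$ is the rank. By Hilbert's irreducibility theorem, it suffices to show that every large $n$ occurs, and that the geometric monodromy group $\Delta$ is then all of $\Sp_{2n}(\FF_q)$.

We use the standard properties of middle convolution, which hold with finite coefficients \cite{DR,Det}. Let $A_s$ and $B_s$ be the local monodromies of $\mathcal D$ and $\mathcal M$ at a finite singular point $s$. The $B_s$ generate $\Delta$, which is absolutely irreducible, and $\rk(B_s-1)=\rk(A_s-1)\le4$. If $A_s=-1$, then $B_s$ is unipotent of order $\ell$. If $A_s$ has no eigenvalue $\pm1$, then the eigenvalues of $B_s$ other than $1$ are those of $-A_s$. Finally,
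$$2n=\sum_s\rk(A_s-1)-\dim\ker(A_\infty+1)=4b+4+2j+4e-\begin{cases}2&\text{if $j+e$ is even,}\\0&\text{if $j+e$ is odd.}\end{cases}$$
The choices $(j,e)=(0,\text{even})$, $(0,\text{odd})$, $(1,\text{even})$, $(2,\text{odd})$ give $2n-4b-4\equiv6,4,2,0\pmod 8$. So every large $n$ occurs. From now on $n$ is large in terms of $b$.

Suppose that $\Delta$ permutes the terms of a nontrivial direct sum decomposition over $\Fbar_\ell$. It does so transitively. A cycle of $h$ terms of dimension $a$ contributes at least $(h-1)a$ to $\rk(B_s-1)$. So each $B_s$ moves terms of total dimension at most $8$, and those of order $\ell\ge7$ move none. Every term is moved by some $B_s$, so $2n\le8(b+2)$, a contradiction.

Suppose that $\Delta$ preserves a decomposition $U\otimes U'$ with $2\le\dim U\le\dim U'$, and write $B_s=g\otimes g'$. If $u\in U$ is nonzero and not an eigenvector of $g$, then $u\otimes U'$ contains no nonzero fixed vector. This would give $\rk(B_s-1)\geq\sqrt{2n}>4$. So every such $g$ is scalar, contradicting irreducibility. Similarly, suppose that $B_s$ carries the first of several tensor factors of equal dimension to the second by a map $g$. Take $u\neq0$ in the first factor and a complement $U''$ of the line through $g(u)$ in the second. Then the product of $u\otimes U''$ with the remaining factors contains no nonzero fixed vector, and its dimension is at least $\sqrt{2n}/2>4$. So the factors cannot be permuted either.

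Theorem~\ref{thm:gs} therefore applies. As $\ell$ is odd and $\Delta$ preserves an alternating form, the normal subgroup it provides is conjugate to $\Sp_{2n}(\FF')$ for a finite field $\FF'$. Comparing traces gives $\FF'\subset\FF_q$. By the Skolem--Noether theorem, every element of $\Delta$ is then conjugate to a scalar multiple of an element of $\GL_{2n}(\FF')$. At a branch point whose inertia group has order divisible by $m$, the element $B_s$ has the eigenvalue $1$ with multiplicity $2n-4>n$, so this scalar lies in $\FF'$. Its trace is $2n-4\pm2(\zeta+\zeta^{-1})$ for a primitive $m$-th root of unity $\zeta$. Hence $\FF'=\FF_q$ and $\Delta=\Sp_{2n}(\FF_q)$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a Chebotarev set, choose a prime $p$ in it by Theorem~\ref{thm:exist}, and apply Theorem~\ref{thm:transfer}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simult}]
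The groups listed are the $S_G(\ell^d)$ for finitely many pairs $(G,d)$ with $-1\in W$. The intersection of the corresponding Chebotarev dense sets is Chebotarev dense, and the primes in a coprime residue class form a Chebotarev set up to finitely many elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
Let $\cP(M,C)$ be given. Choose distinct primes $m_d\equiv1\pmod{2d}$, for $d\le N$, which are unramified in $M$. The fields $M$ and $\QQ(\zeta_{m_d})$ are linearly disjoint. So $\cP(M,C)$ contains a Chebotarev set $\cP'$ whose primes $\ell$ have order exactly $d$ in $(\ZZ/m_d)^\times/\{\pm1\}$, for each $d\le N$. For these primes, $\FF_\ell(\zeta_{m_d}+\zeta_{m_d}^{-1})=\FF_{\ell^d}$.

Let $n_0$ be the largest of the $n_0(m_d)$. By Proposition~\ref{prop:large}, $\PSp_{2n}(\FF_{\ell^d})$ is a Galois group over $\QQ$ for all $n\geq n_0$, all $d\le N$ and all $\ell\geq7$ in $\cP'$. Only the finitely many pairs $(n,d)$ with $n<n_0$ and $d\le N$ remain. By Theorem~\ref{thm:main}, $\cP'$ contains a Chebotarev set for almost all of whose primes these groups are realised as well.
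\end{proof}

\end{document}
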